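\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\La}{\operatorname{La}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bigO}{\mathcal{O}}

\begin{document}

\title{Exact sampling of Weil--Petersson random\\ hyperbolic surfaces in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an algorithm that outputs a closed hyperbolic surface of genus $g$, distributed exactly according to the Weil--Petersson measure, after an expected number of $\bigO(g^4)$ operations on real numbers. The same bound holds for surfaces with up to $g^{1/3}$ cusps or geodesic boundaries of arbitrary lengths. Sampling directly from Mirzakhani's recursion requires a table of $\exp(\Theta(\sqrt g))$ intersection numbers. Following the strategy of Borinsky's global sampling of Feynman graphs, we replace this recursion by one that closes on a few integers, and we lift the closed recursion to a sampler. A comparison with an exactly solvable recursion shows that $\bigO(g)$ trials of a rejection step suffice on average to recover the Weil--Petersson measure on closed surfaces.
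\end{abstract}

\section{Introduction}
\subsection{Geometric motivation}

The Weil--Petersson measure on the moduli space $\MM_g$ is the standard notion of a random hyperbolic surface. Since the work of Guth, Parlier and Young~\cite{GPY} and of Mirzakhani~\cite{Mir13}, much has been proved about the geodesics and the spectrum of such a surface in large genus (see~\cite{Petri} for a survey).

The theory is modelled on that of random regular graphs, with one conspicuous difference. A random regular graph is easy to generate. For Weil--Petersson surfaces, to our knowledge, no sampling algorithm with a runtime polynomial in the genus was known, whether exact or approximate. The measure is Lebesgue measure in Fenchel--Nielsen coordinates, but it has to be taken modulo the mapping class group. The combinatorial models of~\cite{BM,MNP} avoid this difficulty, but they are supported on finitely many points of $\MM_g$.

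\subsection{Overview of the results}

We solve this sampling problem. We describe closed geodesics by their \emph{half-lengths}. For $x\in[0,\infty)^n$, let $\MM_{g,n}(x)$ be the moduli space of hyperbolic surfaces of genus $g$ with labelled geodesic boundaries of lengths $2x_1,\ldots,2x_n$. A boundary of length zero is a cusp. We write $V_{g,n}(x)$ for its Weil--Petersson volume, and $V_g$ if $n=0$.

Runtime is counted in the usual model for the generation of continuous random variables~\cite{Devroye}. Arithmetic and comparisons of real numbers, evaluations of $\exp$, $\log$ and the dilogarithm, and draws of a uniform number in $[0,1]$ each cost one operation.

\begin{theorem}
\label{thm:main}
Let $g\ge2$, $0\le n\le g^{1/3}$ and $x\in[0,\infty)^n$. Algorithm~\ref{algo:surface} returns a pants decomposition and Fenchel--Nielsen coordinates of a surface whose law is exactly the normalized Weil--Petersson measure on $\MM_{g,n}(x)$. Its expected runtime, including preprocessing, is $\bigO(g^4)$, and it needs $\bigO(g^3)$ memory. For $n\le1$, each further sample takes expected time $\bigO(g^3)$. The implied constants are absolute.
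\end{theorem}

The algorithm never evaluates a Weil--Petersson volume, and it never computes with the mapping class group. It contains no unspecified constants. Its output has the correct law for every $n$, and only the runtime bound uses $n\le g^{1/3}$.

\subsection{Relation to previous works}

Our starting point is Borinsky's global sampling algorithm for the moduli space of metric graphs~\cite{Bor}. He replaces the Feynman measure by a tropical one, whose volume recursion remembers only the numbers of loops and legs. He then follows this recursion with random choices and corrects the result by a weight. He also points out the analogy with Mirzakhani's recursion~\cite{Mir07}. We carry the strategy back to hyperbolic surfaces. In~\cite{Bor}, the cost of the correction grows exponentially or faster. The main work here is to show that ours is polynomial.

The idea that Mirzakhani's recursion can be read as a sampling procedure is not new, and it is mentioned in~\cite{Bor}. With exact volumes, this procedure needs intersection numbers indexed by partitions of integers of order $g$, so its table has size $\exp(\Theta(\sqrt g))$. This is the best previous bound that we know. Zograf's fast method for computing volumes~\cite{Zog} does not come from a way of cutting surfaces. In genus zero, Budd and Curien~\cite{BC} encode the measure by trees. Salvatori~\cite{Sal} uses Mirzakhani-type recursions to sample the curve integrals of $\operatorname{Tr}(\phi^3)$ theory.

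For closed surfaces, we use the identity of Luo and Tan~\cite{LT} in the form given by Hu and Tan~\cite{HT}. Moosavian and Pius~\cite{MP} used it to unfold integrals over moduli space. Doan, Parlier and Tan~\cite{DPT} studied its terms as functions of the boundary lengths. We prove the expression that we need in Lemma~\ref{lmm:dilog}, without claiming priority for it.

Several other ingredients have known sources. Sampling along a counting recursion goes back to Nijenhuis and Wilf~\cite{NW}. Huber~\cite{Huber} showed that a recursive upper bound can replace the exact count. Our separation of discrete and continuous choices is an intertwining in the sense of Rogers and Pitman~\cite{RP}. Comparing the number of boundaries with a random walk is Aggarwal's idea~\cite{Agg}, and Section~\ref{sec:lower} is in the spirit of~\cite{DGZZ}. The function $u$ below appears in the large genus formulas of Saad, Shenker and Stanford~\cite{SSS}. Sharp asymptotics for the volumes are proved in~\cite{MZ,Wang,LX}, and we claim no new ones. An exact sampler needs a different kind of estimate, namely an inequality that is compatible with every single step of the recursion.

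\subsection{Plan of the paper}

Section~\ref{sec:pre} recalls the geometric identities and puts them into the form that we need. In Section~\ref{sec:majorant}, we define the closed recursion and bound its solution. Section~\ref{sec:algo} contains the algorithm and the proof of Theorem~\ref{thm:main}. We give two applications in Section~\ref{sec:applications} and list open directions in Section~\ref{sec:perspective}. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

\subsection{A brief overview of the closed recursion}

A monomial $\prod_i x_i^{k_i-1}/k_i!$ in a volume polynomial attaches an odd \emph{label} $k_i$ to each boundary. Mirzakhani's recursion removes a pair of pants. On labels, it first increases one label by an even number $2L$, with a weight $b_L$. It then splits this label in two or merges it with another one. The sum $s$ of all labels becomes $s+2L-3$.

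The total weight of all splits and merges is also $s+2L-3$, up to corrections caused by the labels $1$ and $3$. So the recursion almost forgets how $s$ is distributed among the boundaries. Without the corrections, we would get
\begin{align}
\label{eq:solvable}
f_\chi(s)=\sum_{L\ge0}b_L\,(s+2L-3)\,f_{\chi-1}(s+2L-3),
\qquad \sum_{L\ge0}b_Lt^{2L}=\frac{\pi t}{\sin\pi t},
\end{align}
where $\chi$ is the number of pairs of pants. This equation plays the role of the tropical loop equation of~\cite{Bor}. It has the exact solution
\begin{align}
\label{eq:f}
\sum_{s\in\mathbb Z} f_\chi(s)\,t^{-s}=\frac{(\chi-1)!}{u(t)^{\chi}},
\qquad u(t)=\frac{\sin\pi t-\pi t\cos\pi t}{\pi^3}.
\end{align}
We replace the corrections by their worst case, which depends only on the number $n$ of boundaries. The relative loss per step is $\bigO(n^2/\chi)$. If we always work at a uniformly random boundary, then merges are much more likely than splits once $n$ is large. Hence $n$ typically stays bounded, and the losses multiply to a power of $\chi$.

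\section{Preliminaries}
\label{sec:pre}
\subsection{Removing pairs of pants}

Let $I$ be a finite set and $x\in[0,\infty)^I$. Let $\mathcal S_\chi(x)$ be the space of oriented, possibly disconnected hyperbolic surfaces of Euler characteristic $-\chi$ that have no closed component and whose boundaries are labelled by $I$ and have half-lengths $x$. It is a finite union of products of moduli spaces. For $\chi=0$ and $I=\emptyset$, it is a point. Let $\nu_{\chi,x}$ be $4^{-\chi}$ times its Weil--Petersson measure. All measures are taken in the orbifold sense, so that $V_{0,3}=1$ and $V_{1,1}(x)=(x^2+\pi^2)/12$.

Put $\sigma(t)=1/(1+e^{-t})$. Let $U$ be uniform on $[-1,1]$, let $\epsilon$ be an independent uniform sign, and define
\begin{align}
\label{eq:kernels}
R(x,x';w)=2\,\EE\,\sigma(xU+\epsilon x'-w),\qquad D(x;w)=R(x,0;w).
\end{align}
These are Mirzakhani's functions $\mathcal R$ and $\mathcal D$, written in half-lengths and divided by the length of the first boundary. We use two results from~\cite{Mir07}.

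The first is the \emph{McShane--Mirzakhani identity}. If the component containing the boundary $i$ is not a pair of pants, then
\begin{align}
\label{eq:mcshane}
\sum D(x_i;y+z)+\sum_{j\ne i}\sum R(x_i,x_j;y)=1.
\end{align}
The first sum is over pairs of pants bounded by $i$ and by interior geodesics of half-lengths $y$ and $z$. These two geodesics coincide exactly if the component is a one-holed torus. The last sum is over pairs of pants bounded by $i$, $j$ and an interior geodesic of half-length $y$.

The second is the \emph{integration formula}. Consider surfaces together with disjoint simple closed geodesics of a fixed topological type, which are numbered and have a chosen side. The Weil--Petersson measure on such pairs is obtained as follows. Choose each half-length with the measure $4y\,\dd y$, choose the cut surface with its Weil--Petersson measure, and glue with independent uniform twists.

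\begin{definition}
A \emph{move} $a$ at $i\in I$ is one of the four operations in Table~\ref{tab:moves}. Here $i,j,l$ are distinct elements of $I$. A move removes a pair of pants, changes the set of boundaries, and carries a measure $K_a$ on the half-lengths of the new geodesics. A \emph{move sequence} $a_1,\ldots,a_\chi$ leads through boundary sets $I=I_0,I_1,\ldots,I_\chi=\emptyset$. We write $n_t=|I_t|$.
\end{definition}

\begin{table}[ht]
\centering\small
\begin{tabular}{lllll}
\toprule
move $a$ & removes & adds & measure $K_a$ & label weight $c_a(k,k')$\\
\midrule
merge with $j$ & $i,j$ & $y$ & $R(x_i,x_j;y)\,y\,\dd y$ & $b_Lk_j$ if $p=k_i+k_j+2L-3$\\
split & $i$ & $y,z$ & $2D(x_i;y+z)\,yz\,\dd y\,\dd z$ & $2b_L$ if $p+q=k_i+2L-3$\\
torus & $i$ & none & $\frac12D(x_i;2y)\,y\,\dd y$ & $b_L/8$ if $k_i+2L=3$\\
cap with $\{j,l\}$ & $i,j,l$ & none & $\frac14$ & $\frac14$ if $k_i=k_j=k_l=1$, $L=0$\\
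\bottomrule
\end{tabular}
\caption{The four moves. Added boundaries have half-lengths $y,z$ and labels $p,q$. In the torus move, two sides of the pair of pants are glued along a geodesic of half-length $y$. The last column is explained in Section~\ref{sec:labels}.}
\label{tab:moves}
\end{table}

A move sequence with half-lengths for all new geodesics determines a surface up to twists. For a bounded measurable function $F$ of the surface, let $\overline F$ be its average over these twists.

\begin{proposition}
\label{prop:unfold}
We have
\begin{align*}
\int F\,\dd\nu_{\chi,x}=\sum_{a_1,\ldots,a_\chi}\frac1{n_0\cdots n_{\chi-1}}\int \overline F\;K_{a_1}\cdots K_{a_\chi}.
\end{align*}
\end{proposition}
\begin{proof}
Fix $i\in I$. The surfaces on which $i$ belongs to a component that is a pair of pants give the cap moves. On all other surfaces, multiply $F$ by~\eqref{eq:mcshane} and apply the integration formula. Each new geodesic contributes $4y\,\dd y$. In the split and torus moves, we divide by $2$ for the order of the two interior sides of the pair of pants. The normalization of $\nu$ contributes $\frac14$. Hence, $\nu_{\chi,x}$ is the image under gluing with uniform twists of
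\begin{align}
\label{eq:onestep}
\sum_{a\text{ at }i}K_a\,\nu_{\chi-1,x'},
\end{align}
where $x'$ lists the half-lengths of the boundaries after the move. Average over $i$ and iterate.
\end{proof}

\subsection{Labels}
\label{sec:labels}

A \emph{labelling} $k$ assigns a positive odd integer to each boundary. Put $|k|=\sum_ik_i$ and $m_k(x)=\prod_ix_i^{k_i-1}/k_i!$. Let $k$ and $k'$ be labellings before and after a move $a$. If they agree on all untouched boundaries and satisfy the condition in Table~\ref{tab:moves} for some integer $L\ge0$, then the table defines $c_a(k,k')$. Otherwise, $c_a(k,k')=0$. In each case, $L$ is determined by
\begin{align*}
|k'|=s_L:=s+2L-3,\qquad\text{where }s=|k|.
\end{align*}
The numbers $b_L$ from~\eqref{eq:solvable} increase from $b_0=1$ and $b_1=\pi^2/6$ to the limit $2$; see~\cite[Lemma~2.1]{MZ}, where $a_L=b_L/2$.

\begin{lemma}
\label{lmm:intertwine}
For every move $a$ and labelling $k'$, we have $\int m_{k'}(x')\,K_a=\sum_k m_k(x)\,c_a(k,k')$.
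\end{lemma}
This computation is due to Mirzakhani. We repeat it to fix the normalizations.
\begin{proof}
For $0<t<1$, we have $\int_{\mathbb R}\sigma(v-w)e^{tw}\dd w=\pi e^{tv}/\sin\pi t$. Folding the negative half-axis with $\sigma(w)=1-\sigma(-w)$ and averaging over $\pm v$ gives
\begin{align*}
\int_0^\infty\big(\sigma(v-w)+\sigma(-v-w)\big)\sinh(tw)\,\dd w=\frac{\pi\cosh tv}{\sin\pi t}-\frac1t.
\end{align*}
Take the coefficient of $t^p$ for odd $p$, and average over $v=x_iU+\epsilon x_j$. We obtain
\begin{align*}
\int_0^\infty R(x_i,x_j;w)\frac{w^p}{p!}\dd w=\sum_{k_i+k_j+2L-3=p}b_L\,k_j\,\frac{x_i^{k_i-1}}{k_i!}\frac{x_j^{k_j-1}}{k_j!}.
\end{align*}
This is the claim for a merge. For $x_j=0$, only $k_j=1$ remains, and we get the moments of $D$. The split follows because the convolution of $y^p/p!$ and $z^q/q!$ is $w^{p+q+1}/(p+q+1)!$. The torus follows with $w=2y$ and $p=1$. The cap is immediate.
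\end{proof}

By~\eqref{eq:onestep} and induction, the total mass of $\nu_{\chi,x}$ is a polynomial $\sum_kZ_\chi(k)\,m_k(x)$, and
\begin{align}
\label{eq:Zrec}
Z_\chi(k)=\sum_{a\text{ at }i}\ \sum_{k'}c_a(k,k')\,Z_{\chi-1}(k')\qquad\text{for each }i\in I.
\end{align}
We call $(\chi,n,s)$ \emph{admissible} if it equals $(0,0,0)$, or if $1\le n\le s\le3\chi$ and $n\equiv s\equiv\chi \pmod 2$. A labelled move sequence with non-zero weights only visits admissible triples, where $\chi$ counts the remaining moves. This follows by induction from the end of the sequence.

\subsection{The Luo--Tan identity}

A closed surface has no boundary at which to start, so the first pair of pants needs another identity. Let $\LL(r)=\operatorname{Li}_2(r)+\frac12\log r\log(1-r)$ be the Rogers dilogarithm, and put $\Lambda(p)=\LL(p/(1+p))$. The function $\LL$ increases on $[0,1]$ and satisfies
\begin{align}
\label{eq:rogers}
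\LL(r)+\LL(1-r)=\frac{\pi^2}6,\qquad \LL(r^2)+2\Lambda(r)=2\LL(r).
\end{align}
For a pair of pants with half-lengths $x_1,x_2,x_3>0$, and for $\{i,j,l\}=\{1,2,3\}$, put
\begin{gather*}
X_i=e^{-2x_i},\qquad Y_l=\frac{\cosh x_l+\cosh(x_i-x_j)}{\cosh x_l+\cosh(x_i+x_j)},\qquad Q_l=\frac{X_i(1-Y_j)^2}{Y_j(1-X_i)^2},\\
\La(X,Y)=\LL(Y)-\LL\Big(\frac{1-X}{1-XY}\Big)+\LL\Big(\frac{1-Y}{1-XY}\Big),\\
E_l=\LL(Q_l)+\La(X_i,Y_j)+\La(X_j,Y_i).
\end{gather*}

\begin{theorem}[Luo--Tan, Hu--Tan; {\cite[Theorems 1.1 and 2.1]{LT}}, \cite{HT}]
\label{thm:LT}
On a closed hyperbolic surface of genus $g$, give each embedded pair of pants with three distinct boundary geodesics the weight
\begin{align}
\label{eq:LT3}
4\pi^2-8\sum_l\big(\LL(1-Y_l)+E_l\big).
\end{align}
Give each pair of an embedded one-holed torus and a simple closed geodesic in its interior the weight
\begin{align}
\label{eq:LT1}
4\pi^2-8\Big(\sum_l\LL(1-Y_l)+E_3+2\La(e^{-x},Y_1)\Big).
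\end{align}
Here $x$ and $y$ are the half-lengths of the boundary and of the interior geodesic, and $(x_1,x_2,x_3)=(y,y,x)$. The sum of all weights is $8\pi^2(g-1)$.
\end{theorem}

These expressions contain large cancellations. The next lemma removes them.

\begin{lemma}
\label{lmm:dilog}
Let $P=e^{-x_1-x_2-x_3}$, $\alpha=e^{-2y}$ and $\beta=e^{-x}$. The weights~\eqref{eq:LT3} and~\eqref{eq:LT1} equal $16\varphi_3$ and $16\varphi_1$, where
\begin{align*}
\varphi_3&=\sum_{i=1}^3\Big(\LL(X_i)+\Lambda(P)-\LL\Big(\frac{X_i+P}{1+P}\Big)\Big),\\
\varphi_1&=\LL(\alpha)+\LL(\beta)+\Lambda(\alpha\beta)-\LL\Big(\frac{\alpha+\beta}{1+\alpha\beta}\Big).
\end{align*}
Both functions lie between $0$ and $\widehat\varphi(v)=\frac32(2+v)e^{-v}$, where $v=x_1+x_2+x_3$ for $\varphi_3$ and $v=\max(x,2y)$ for $\varphi_1$.
\end{lemma}
\begin{proof}
We have $2\,\dd\LL(r)=\log r\,\dd\log(1-r)-\log(1-r)\,\dd\log r$. So a linear combination of terms $\LL(r)$ is constant if the same combination of the symbols $[r]=r\wedge(1-r)$ vanishes. Here $\wedge$ is alternating and turns products into sums in each argument.

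Put $p_i=e^{x_i-x_j-x_l}$, so that $X_i=p_jp_l$ and $P=p_1p_2p_3$. Abbreviate
\begin{align*}
A_i=1+p_i,\quad A_0=1+P,\quad A=A_0A_1A_2A_3,\quad S_i=1-X_i,\quad N_{ij}=1+p_j+X_i+P.
\end{align*}
By~\eqref{eq:rogers}, $\La(X_i,Y_j)=\LL(Y_j)+\LL(\lambda_{ij})-\LL(\lambda'_{ij})$, where $\lambda_{ij}=\frac{X_i(1-Y_j)}{1-X_iY_j}$ and $\lambda'_{ij}=\frac{Y_j(1-X_i)}{1-X_iY_j}$. With $r_i=(X_i+P)/(1+P)$, all arguments factor:
\begin{align*}
\renewcommand{\arraystretch}{2.2}
\begin{array}{c|ccccc}
 & Y_j & Q_l & \lambda_{ij} & \lambda'_{ij} & r_i\\ \hline
r & \dfrac{p_jA_iA_l}{A_jA_0} & \dfrac{p_lS_l^2}{A} & \dfrac{X_iS_l}{N_{ij}} & \dfrac{p_jA_iA_l}{N_{ij}} & \dfrac{X_iA_i}{A_0}\\
1-r & \dfrac{S_iS_l}{A_jA_0} & \dfrac{N_{ij}N_{ji}}{A} & \dfrac{A_jA_0}{N_{ij}} & \dfrac{S_l}{N_{ij}} & \dfrac{S_i}{A_0}
\end{array}
\end{align*}
In particular, $[\lambda_{ij}]-[\lambda'_{ij}]=X_iS_l\wedge A_jA_0-p_jA_iA_l\wedge S_l+N_{ij}\wedge Q_l$. Expanding gives
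\begin{align*}
[Q_l]+[\lambda_{ij}]-[\lambda'_{ij}]+[\lambda_{ji}]-[\lambda'_{ji}]&=-[X_l]+P\wedge A_0+p_i\wedge A_i+p_j\wedge A_j-p_l\wedge A_l,\\
\sum_i[Y_i]&=\sum_i\big(2[r_i]-[X_i]+P\wedge A_0-p_i\wedge A_i\big).
\end{align*}
The symbol of $\Lambda(p)$ is $-p\wedge(1+p)$, and all arguments tend to $0$ as $x_1=x_2=x_3\to\infty$. Therefore,
\begin{align}
\label{eq:El}
E_l&=\LL(Y_i)+\LL(Y_j)-\LL(X_l)-\Lambda(P)-\Lambda(p_i)-\Lambda(p_j)+\Lambda(p_l),\\
\notag
\sum_i\LL(Y_i)&=\sum_i\big(2\LL(r_i)-\LL(X_i)-\Lambda(P)+\Lambda(p_i)\big).
\end{align}
The weight~\eqref{eq:LT3} equals $8\sum_l(\LL(Y_l)-E_l)$. Substituting both identities gives $16\varphi_3$.

For the torus, $p_1=p_2=\beta$, $p_3=\alpha/\beta$ and $Y_1=Y_2=r:=(\alpha+\beta)/(1+\alpha\beta)$. By~\eqref{eq:El} and~\eqref{eq:rogers},
\begin{align*}
E_3=\LL(Q_3)+2\La(\alpha,r)=2\LL(r)-2\LL(\beta)-\Lambda(\alpha\beta)+\Lambda(\alpha/\beta).
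\end{align*}
Exchanging $\alpha$ and $\beta$ turns $Q_3=\frac{\alpha(1-\beta)^2}{(\alpha+\beta)(1+\alpha\beta)}$ into $1-Y_3$. So the same identity evaluates $\LL(1-Y_3)+2\La(\beta,r)$. Inserting both into~\eqref{eq:LT1} and using $\Lambda(p)+\Lambda(1/p)=\pi^2/6$ gives $16\varphi_1$.

The function $t\mapsto\LL(1-e^{-t})$ vanishes at $0$ and has the decreasing derivative $\frac12\big(\frac t{e^t-1}-\log(1-e^{-t})\big)$. Hence, it is subadditive. As $1-r_i=\frac{1-X_i}{1+P}$ and $1-r=\frac{(1-\alpha)(1-\beta)}{1+\alpha\beta}$, we get $\varphi_3,\varphi_1\ge0$.

For the upper bounds, note that $r_i\ge X_i$ and $r\ge\max(\alpha,\beta)$, and that $\LL\le2\Lambda$ by~\eqref{eq:rogers}. So both functions are at most $3\Lambda(e^{-v})$. Finally,
\begin{align*}
-\frac{\dd}{\dd v}\Lambda(e^{-v})=\frac12\Big(\log(1+e^{-v})+\frac v{1+e^v}\Big)\le\frac{1+v}2\,e^{-v},
\end{align*}
and integration from $v$ to $\infty$ gives $\Lambda(e^{-v})\le\frac12(2+v)e^{-v}$.
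\end{proof}

\section{A closed majorant of Mirzakhani's recursion}
\label{sec:majorant}
\subsection{The majorant}

Fix a labelling $k$ of $n\ge1$ boundaries with sum $s$. We sort the pairs $(a,k')$ with $c_a(k,k')>0$ into \emph{classes} $(L,n')$, where $n'$ is the number of boundaries after the move. Define
\begin{align}
\label{eq:W}
\begin{aligned}
W_{L,n-1}(n,s)&=b_L\Big(s-\frac sn+\frac{\mathbf 1_{L\le1}}8\Big),\\
W_{L,n+1}(n,s)&=b_L\Big(\frac sn+\max(2L-3,-1)\Big),\\
W_{L,n-3}(n,s)&=\mathbf 1_{L=0}\,\frac{(n-1)(n-2)}8.
\end{aligned}
\end{align}

\begin{lemma}
\label{lmm:class}
The sum of $c_a(k,k')/n$ over the class $(L,n')$, including moves at all $i\in I$, is at most $W_{L,n'}(n,s)$.
\end{lemma}
\begin{proof}
At a fixed $i$, the merges weigh at most $b_L(s-k_i)$. The torus move weighs at most $b_L/8$ and requires $L\le1$. The splits weigh $b_L\max(k_i+2L-3,0)\le b_L(k_i+\max(2L-3,-1))$. There are $\binom{n-1}2$ caps. Average over $i$.
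\end{proof}

\begin{definition}
Put $M_0(0,0)=1$, and put $M_\chi(n,s)=0$ if $(\chi,n,s)$ is not admissible. For all other triples, define the \emph{majorant} by
\begin{align}
\label{eq:Mrec}
M_\chi(n,s)=\sum_{L,n'}W_{L,n'}(n,s)\,M_{\chi-1}(n',s_L).
\end{align}
\end{definition}

Up to level $\chi$, there are $\bigO(\chi^3)$ admissible triples, and each sum has $\bigO(\chi)$ non-zero terms. So the table of all these values takes $\bigO(\chi^4)$ operations. The rest of this section is only needed for the runtime bound.

\subsection{The exactly solvable recursion}

Define $f_\chi(s)$ for $\chi\ge1$ by the Laurent expansion~\eqref{eq:f} at $t=0$. We have $u'(t)=t\sin(\pi t)/\pi$. Applying $-t\partial_t$ to $u^{-(\chi-1)}$ therefore proves~\eqref{eq:solvable} for $\chi\ge2$.

The product formula for the Bessel function $J_{3/2}$ gives $u(t)=\frac{t^3}3\prod_j(1-t^2/t_j^2)$. Here the $\pi t_j$ are the positive solutions of $\tan z=z$, so $t_j>1$. It follows that
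\begin{align}
\label{eq:positive}
\frac1{u(t)}=t^{-3}\sum_{j\ge0}e_jt^{2j},\qquad \frac{tu'(t)}{u(t)}=3-\sum_{j\ge1}\kappa_jt^{2j},
\end{align}
with positive and exponentially decreasing coefficients. We have $e_0=3$ and $e_1=3\pi^2/10$. Also $\sum_j\kappa_j=3$, because $u'(1)=0$. Hence, $f_\chi(s)$ is positive if $s\le3\chi$ and $s\equiv\chi\pmod2$, and it is zero otherwise.

Since $u(1)=\pi^{-2}$ and $u'(1)=0$, the numbers $\pi^{-2\chi}f_\chi(s)/(\chi-1)!$ form the law of a sum of $\chi$ independent copies of a centred variable with exponential tails. Its fourth moment is $\bigO(\chi^2)$, so
\begin{align}
\label{eq:moment}
\sum_s|s|^3f_\chi(s)\le C\chi^{3/2}(\chi-1)!\,\pi^{2\chi}.
\end{align}

\begin{lemma}
\label{lmm:rho}
Let $\chi\ge2$, $1\le s\le3\chi$ and $s\equiv\chi\pmod2$. The numbers $\rho_L=b_Lf_{\chi-1}(s_L)/f_\chi(s)$ satisfy
\begin{align*}
&\text{\rm(a)}\ \ \sum_Ls_L\rho_L=1, &&\text{\rm(b)}\ \ 3\rho_0+\tfrac95\rho_1\le\frac1{\chi-1},\\
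&\text{\rm(c)}\ \ \rho_L\le C/\chi\text{ for all }L, &&\text{\rm(d)}\ \ \sum_LL\rho_L\le C\min(1,\chi/s^2).
\end{align*}
\end{lemma}
\begin{proof}
Statement (a) is~\eqref{eq:solvable}. From $u^{-\chi}=u^{-1}u^{-(\chi-1)}$, we get $\sum_L(e_L/b_L)\rho_L=1/(\chi-1)$. This gives (b), and it gives (c) for $L\le3$.

Each $f_\chi$ satisfies $f_\chi(r)\ge f_\chi(r+2)$ for $r\ge3$. This is clear for $\chi=1$. For $\chi\ge2$, eq.~\eqref{eq:solvable} writes the difference as $\sum_L(b_L-b_{L-1})(r+2L-3)f_{\chi-1}(r+2L-3)$ with $b_{-1}=0$, and all terms are non-negative. So $\rho_L\le2\rho_3$ for $L\ge3$, which proves (c).

We have $s_L\ge L$ for $L\ge2$, while $s_0\ge-2$ and $s_1\ge0$. So (a) and (b) show that the sum in (d) is bounded. It remains to treat $s\ge6$. Write $F=f_{\chi-1}$. Applying $-t\partial_t$ to $u^{-(\chi-1)}$ and using the second series in~\eqref{eq:positive} gives
\begin{align*}
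rF(r)=(\chi-1)\sum_j\kappa_j\big(F(r)-F(r+2j)\big).
\end{align*}
For $r\ge3$, sum this identity over $r,r+2,\ldots$ The right-hand side telescopes, and monotonicity yields
\begin{align*}
r\sum_{i\ge0}F(r+2i)\le(\chi-1)\sum_jj\kappa_j\,F(r)\le C\chi F(r).
\end{align*}
Now sum over $r=s_1,s_2,\ldots$ to get $\sum_LLF(s_L)\le(C\chi/s_0)\sum_LF(s_L)$. We have $1\le b_L\le2$, and $\sum_L\rho_L\le1/s_0$ by (a). As $s_0\ge s/2$, statement (d) follows.
\end{proof}

\subsection{The size of the majorant}

\begin{theorem}
\label{thm:upper}
If $(\chi,n,s)$ is admissible and $1\le n\le\max(3,\chi^{1/3})$, then $M_\chi(n,s)\le C\chi f_\chi(s)$.
\end{theorem}

For the proof, we divide~\eqref{eq:Mrec} by $f_\chi(s)$. For $\chi\ge2$, the ratio $r_\chi(n,s)=M_\chi(n,s)/f_\chi(s)$ satisfies $r_\chi=Tr_{\chi-1}$, where
\begin{align*}
(Th)(n,s)=\sum_{L,n'}\frac{W_{L,n'}(n,s)}{b_L}\,\rho_L\,h(n',s_L).
\end{align*}
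This positive operator maps functions on admissible triples of level $\chi-1$ to such functions of level $\chi$. Terms with an inadmissible target are omitted. By Lemma~\ref{lmm:rho}(a) and (b),
\begin{align}
\label{eq:T1}
T1\le1+\frac{17+(n-1)(n-2)}8\rho_0+\frac{\rho_1}8\le1+\frac{\gamma(n)}{\chi-1},
\qquad\gamma(n)=\frac{17+(n-1)(n-2)}{24}.
\end{align}
The next lemma pays for the loss $\gamma(n)$ with the downward drift of $n$.

\begin{lemma}
\label{lmm:drift}
There are constants $B,H\ge1$ and $\chi_0$ such that the functions
\begin{align*}
\Psi_\chi(n,s)=\psi_\chi(n)\big(1+G_\chi(s)\big),\quad
\psi_\chi(n)=2^{n-3}\prod_{j=1}^n\Big(1+\frac j{\sqrt\chi}\Big),\quad
G_\chi(s)=e^{H(B+1-s/\sqrt\chi)}
\end{align*}
satisfy $T\Psi_{\chi-1}\le0.99\,\Psi_\chi+1-\gamma(n)$ at all admissible triples with $\chi\ge\chi_0$.
\end{lemma}
\begin{proof}
Write $\bar n=n/\sqrt\chi$ and $\bar s=s/\sqrt\chi$, so that $\bar n\le\bar s\le3\sqrt\chi$. Abbreviate $\psi=\psi_\chi(n)$ and $G=G_\chi(s)$. We assume that $\chi\ge\max(36,25H^2)$.

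\emph{The factor $\psi$.} An admissible target has $n'\le\min(2n,3\chi-3)$. Hence,
\begin{align*}
\frac{\psi_{\chi-1}(n')}{\psi_\chi(n')}\le e^{n'/(2\chi-2)}\le\min\Big(5,\,1+\frac{6n}\chi\Big)\le\min(5,\,1+\bar n).
\end{align*}
For admissible targets, it follows that
\begin{align}
\label{eq:ratios}
\frac{\psi_{\chi-1}(n-1)}\psi\le\frac12,\qquad
\frac{\psi_{\chi-1}(n+1)}\psi\le2+22\bar n,\qquad
\frac{\psi_{\chi-1}(n-3)}\psi\le\frac\chi{8(n-1)(n-2)}.
\end{align}
As $s\le s_L$ for $L\ge2$, Lemma~\ref{lmm:rho} gives $s\sum_L\rho_L\le1+3\rho_0+\rho_1\le1+C/\chi$. So the coefficients of $T$ with $n'=n-1$ sum to at most $1-1/n+C/\chi$. Those with $n'=n+1$ sum to at most $(1+C/\chi)/n+C\min(1,\bar s^{-2})$, by Lemma~\ref{lmm:rho}(d). The term with $n'=n-3$ contributes at most $\rho_0\chi\psi/64\le\psi/96$ to $T\psi_{\chi-1}$. Using $\bar n\le\bar s$ and $\chi^{-1/2}\le4/(1+\bar s)$, we obtain
\begin{align}
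\label{eq:Tpsi}
T\psi_{\chi-1}\le\Big(\frac12+\frac3{2n}+\frac1{96}+\frac C{1+\bar s}\Big)\psi\le C\psi.
\end{align}

\emph{The factor $G$.} For an admissible target, we have $G_{\chi-1}(s_L)/G\le e^{-H(2L-3)/\sqrt\chi}\le2e^{-2HL/\sqrt\chi}$. So~\eqref{eq:Tpsi} gives
\begin{align}
\label{eq:TG1}
T(\psi_{\chi-1}G_{\chi-1})\le C\psi G.
\end{align}
If $\bar s\le B+2$, then we can do better. For each $L$, the two coefficients with $n'=n\pm1$ sum to at most $(s+2L)\rho_L\le C(s+2L)/\chi$. Their ratios in~\eqref{eq:ratios} are at most $CB$. Hence,
\begin{align}
\label{eq:TG2}
\frac{T(\psi_{\chi-1}G_{\chi-1})}{\psi G}\le\frac1{48}+CB\sum_{L\ge0}\frac{s+2L}\chi e^{-2HL/\sqrt\chi}\le\frac1{48}+\frac{CB^2}H.
\end{align}

\emph{Choice of constants.} None of the constants $C$ depends on $B$ or $H$. We choose $B$ large, then $H$ large, and claim that
\begin{align}
\label{eq:TPsi}
T\Psi_{\chi-1}\le\Big(\frac12+\frac3{2n}+\frac1{96}+\frac1{100}\Big)\psi+\frac{\psi G}2.
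\end{align}
We may assume that the right-hand side of~\eqref{eq:TG2} is at most $\frac14$. If $\bar s\le B$, then $G\ge e^H$, so $T\psi_{\chi-1}\le C\psi\le\psi G/4$. If $B<\bar s\le B+2$, then we combine~\eqref{eq:Tpsi} and~\eqref{eq:TG2}. If $\bar s>B+2$, then $G\le e^{-H}$, and we combine~\eqref{eq:Tpsi} and~\eqref{eq:TG1}. This proves~\eqref{eq:TPsi}.

Since $\frac1{96}+\frac2{100}<\frac1{30}$, it remains to check that
\begin{align*}
\Big(\frac12-\frac3{2n}-\frac1{30}\Big)\psi\ \ge\ \gamma(n)-1=\frac{(n-1)(n-2)-7}{24}.
\end{align*}
For $n=1,2,3$, the left-hand side tends to $-\frac{31}{120},-\frac{17}{120},-\frac4{120}$ as $\chi\to\infty$. The right-hand side is $-\frac{35}{120},-\frac{35}{120},-\frac{25}{120}$. For $n=4$, the left-hand side is positive and the right-hand side is negative. For $n\ge5$, the left-hand side is at least $2^{n-3}/6\ge(n-1)(n-2)/24$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
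By~\eqref{eq:T1} and Lemma~\ref{lmm:drift}, we have $T(\chi-1+\Psi_{\chi-1})\le\chi+\Psi_\chi$ for $\chi\ge\chi_0$. There are only finitely many admissible triples of bounded level. So induction gives
\begin{align}
\label{eq:rbound}
r_\chi\le C(\chi+\Psi_\chi)\qquad\text{for all }\chi\ge1.
\end{align}
As $G_\chi$ is bounded, this proves the theorem for $n\le3$.

Let $n\le\chi^{1/3}$, where we may assume that $\chi$ is large. Put $m=200n$, so that $\chi-m\ge\max(\chi_0,\chi/2)$. We evaluate everything at $(\chi,n,s)$. Within $m$ steps, the number of boundaries is at most $201n$. So~\eqref{eq:T1} gives $T^j1\le(1+Cn^2/\chi)^m\le C$ for $j\le m$. By Lemma~\ref{lmm:drift}, we have $T^j\Psi_{\chi-j}\le0.99\,T^{j-1}\Psi_{\chi-j+1}+T^{j-1}1$. Since $\Psi_\chi\le C4^n$ and $0.99^{200}<\frac14$, this yields $T^m\Psi_{\chi-m}\le C$. Now~\eqref{eq:rbound} gives $r_\chi=T^mr_{\chi-m}\le C\,T^m(\chi+\Psi_{\chi-m})\le C\chi$.
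\end{proof}

\subsection{A lower bound for bordered surfaces}
\label{sec:lower}

This section is not needed for closed surfaces. For $n\ge1$ and $\chi=2g-2+n$, write $4^{-\chi}V_{g,n}(x)=\sum_kZ^{\mathrm c}_\chi(k)\,m_k(x)$. For $n=1$, we have $Z^{\mathrm c}_\chi=Z_\chi$.

\begin{proposition}
\label{prop:lower}
Let $k$ be a labelling of $n\ge1$ boundaries with sum $s$, and let $(\chi,n,s)$ be admissible. Then $Z_\chi(k)\ge cf_\chi(s)$. If $\chi=2g-2+n$ with $g\ge2$ and $n\le g^{1/3}$, then also $Z_\chi^{\mathrm c}(k)\ge cf_\chi(s)/\chi$.
\end{proposition}
\begin{proof}
For $\chi\ge2$, apply~\eqref{eq:Zrec} at a boundary with the largest label. For each $L$, the merges and splits have total weight $b_Ls_L$, unless $L=0$ and all labels are $1$. In that case $s=n$, and we compare $s_0=n-3$ with the weight $(n-1)(n-2)/8$ of the caps. This weight is at least $s_0$ for $n\ge8$ and at least $s_0-\frac12$ for $4\le n\le7$. For $n\le3$, we have $s_0\le0$.

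So $Z_\chi(k)/f_\chi(s)$ is at least a non-negative combination of the same ratios at admissible labellings of level $\chi-1$. By Lemma~\ref{lmm:rho}, the coefficients sum to at least $1$ if $s\ge8$, and to at least $1-\rho_0/2\ge\frac56$ in general. The coefficients of targets with $s_L\le7$ sum to at most $C/\chi$, because these only occur for $s\le10$ and $L\le4$.

Let $\theta_\chi$ be the smallest ratio at level $\chi$, and let $\theta^*_\chi\ge\theta_\chi$ be the smallest one with $s\ge8$. All $\theta_\chi$ are positive, because $Z_1(1)$, $Z_1(3)$ and $Z_1(1,1,1)$ are. For large $\chi$, we have shown that
\begin{align*}
\theta_\chi\ge\Big(1-\frac C\chi\Big)\theta^*_{\chi-1},\qquad
\theta_\chi^*\ge\Big(1-\frac C\chi\Big)\theta^*_{\chi-1}+\frac C\chi\,\theta_{\chi-1}.
\end{align*}
Hence, $\theta_\chi^*\ge(1-C/\chi^2)\min(\theta^*_{\chi-1},\theta^*_{\chi-2})$. So $\theta^*_\chi$ and $\theta_\chi$ are bounded away from zero.

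For the second claim, fix $g$. Let $\mu_n$ be the largest number such that $Z^{\mathrm c}_\chi(k)\ge\mu_n\frac snf_\chi(s)$ for all labellings of $n$ boundaries. The first claim and $s\le3\chi$ give $\mu_1\ge c/g$. Mirzakhani's recursion for connected surfaces~\cite[recursion (III)]{MZ} consists of the merge terms of~\eqref{eq:Zrec}, with $Z^{\mathrm c}$ in place of $Z$, and of further non-negative terms. Apply it at a boundary with the smallest label. The merges weigh at least $b_Ls(n-1)/n$, except that up to $n-1$ is lost for $L=0$ from pairs of labels $1$. Therefore, for $n\ge2$,
\begin{align*}
\frac{Z^{\mathrm c}_\chi(k)}{f_\chi(s)}\ge\mu_{n-1}\Big(\frac sn\sum_Ls_L\rho_L-s\rho_0\Big)\ge\mu_{n-1}\,\frac sn\Big(1-\frac n{3g}\Big).
\end{align*}
For $n^2\le g$, this gives $\mu_n\ge\frac23\mu_1$. The claim follows because $s\ge n$.
\end{proof}

\section{Global sampling of hyperbolic surfaces}
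\label{sec:algo}
\subsection{Unfolding the moduli space}
\label{sec:opening}

We treat bordered and closed surfaces together by means of an \emph{opening}. It consists of a set $I_0$ of $n_0$ boundaries and two measures $K_0\le\widehat K_0$ on the initial half-lengths.

If $n\ge1$, then put $\chi=2g-2+n$. There is one opening, with $n_0=n$, and $K_0=\widehat K_0$ is the unit mass at the given vector $x$.

If $n=0$, then put $\chi=2g-3$. There are two openings:
\begin{itemize}
\item a pair of pants, with $n_0=3$ and $K_0=4\varphi_3\,x_1x_2x_3\,\dd x_1\dd x_2\dd x_3$;
\item a one-holed torus with an interior geodesic, with $n_0=1$ and $K_0=3\varphi_1\,xy\,\dd x\,\dd y$.
\end{itemize}
In both cases, $\widehat K_0$ is obtained by replacing $\varphi_3$ or $\varphi_1$ with $\widehat\varphi(v)$ from Lemma~\ref{lmm:dilog}. The surface described by a move sequence is glued to the opening. The result is always connected and has genus $g$.

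\begin{proposition}
\label{prop:global}
Let $\mu$ be the Weil--Petersson measure on $\MM_{g,n}(x)$. Summing over all openings and all move sequences that give a connected surface, we have
\begin{align}
\label{eq:global}
\sum\frac1{n_0\cdots n_{\chi-1}}\int\overline F\;K_0K_{a_1}\cdots K_{a_\chi}=\mathcal N\int F\,\dd\mu,
\end{align}
where $\mathcal N=4^{-\chi}$ for $n\ge1$, and $\mathcal N=\frac3{16}\pi^2(g-1)\,4^{-\chi}$ for $n=0$.
\end{proposition}
\begin{proof}
For $n\ge1$, this is Proposition~\ref{prop:unfold} restricted to connected surfaces. For $n=0$, the weights $\varphi_3$ and $\varphi_1$ sum to $\pi^2(g-1)/2$ on every surface, by Theorem~\ref{thm:LT} and Lemma~\ref{lmm:dilog}. Multiply $F$ by this sum and apply the integration formula. Ordering the three boundaries of a pair of pants gives the factor $4^3/3!=\frac83\cdot4$. Choosing a side of the geodesic in a torus gives $4^2/2=\frac83\cdot3$. The complement of the opening carries the measure $4^\chi\nu_{\chi,x}$, to which Proposition~\ref{prop:unfold} applies.
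\end{proof}

For a labelling $k$ of $I_0$, put
\begin{align*}
\omega(k)=\int m_k\,\widehat K_0,\qquad\text{and let}\qquad\Omega=\sum_{\text{openings}}\ \sum_k\omega(k)\,M_\chi(n_0,|k|).
\end{align*}
For $n\ge1$, we have $\omega(k)=m_k(x)$. For $n=0$, homogeneity shows that the variable $v$ has a density proportional to $(2+v)v^{s+2}e^{-v}$ under $m_k\widehat K_0$, where $s=|k|$. Integration gives
\begin{align}
\label{eq:omega}
\omega(k)=6(s+5)\ \text{ if }n_0=3,\qquad\omega(k)=\tfrac9{16}(s+2)(s+3)(s+5)\ \text{ if }n_0=1.
\end{align}

\subsection{The sampling algorithm}

There are two routines. The first makes all discrete choices. The second adds lengths and twists.

\begin{algorithm}[Sampling a labelled move sequence]\mbox{}
\label{algo:labels}

\textbf{Input:} $g$, $n$, $x$ and the table of the majorant.

\textbf{Output:} An opening and a sequence $k^0,a_1,k^1,\ldots,a_\chi,k^\chi$, or failure.
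\begin{enumerate}
\item Pick an opening and a labelling $k^0$ with probability $\omega(k^0)M_\chi(n_0,|k^0|)/\Omega$.
\item For $t=1,\ldots,\chi$, put $s=|k^{t-1}|$ and do the following.
\begin{enumerate}
\item Pick a class $(L,n')$ with probability
\begin{align*}
\frac{W_{L,n'}(n_{t-1},s)\,M_{\chi-t}(n',s_L)}{M_{\chi-t+1}(n_{t-1},s)}.
\end{align*}
\item Pick a pair $(a_t,k^t)$ in this class with probability
\begin{align*}
\frac{c_{a_t}(k^{t-1},k^t)}{n_{t-1}\,W_{L,n'}(n_{t-1},s)}.
\end{align*}
With the remaining probability, stop and report failure.
\end{enumerate}
\end{enumerate}
\end{algorithm}

Step~2(a) is well defined by~\eqref{eq:Mrec}, and Step~2(b) by Lemma~\ref{lmm:class}.

\begin{algorithm}[Sampling a hyperbolic surface]\mbox{}
\label{algo:surface}

\textbf{Input:} $g$, $n$, $x$ and the table of the majorant.

\textbf{Output:} A pants decomposition with lengths and twists.

Repeat the following \emph{trial} until it succeeds. We write $x^t$ for the half-lengths on $I_t$.
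\begin{enumerate}
\item Run Algorithm~\ref{algo:labels}. The trial fails if that algorithm fails, or if the moves describe a disconnected surface.
\item Draw the half-lengths of the opening from the probability measure $m_{k^0}(x^0)\widehat K_0/\omega(k^0)$. Continue with probability $\dd K_0/\dd\widehat K_0$. Otherwise, the trial fails.
\item For $t=1,\ldots,\chi$, draw the new half-lengths of the move $a_t$ from the probability measure proportional to $m_{k^t}(x^t)K_{a_t}$.
\item Draw an independent uniform twist for each interior geodesic, and return the surface.
\end{enumerate}
\end{algorithm}

\begin{theorem}
\label{thm:correct}
A trial succeeds with probability $\mathcal NV_{g,n}(x)/\Omega$. Given success, the surface has the normalized Weil--Petersson law.
\end{theorem}
\begin{proof}
The probabilities in Algorithm~\ref{algo:labels} telescope. It returns a given opening and labelled sequence with probability
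\begin{align*}
\frac{\omega(k^0)}{\Omega\,n_0\cdots n_{\chi-1}}\prod_{r=1}^\chi c_{a_r}(k^{r-1},k^r).
\end{align*}
Fix an opening and a move sequence that give a connected surface. Consider the event that these are chosen and that Step~2 does not fail. We claim that, on this event, the labellings $k^t,\ldots,k^\chi$ and the half-lengths drawn up to the move $a_t$ have the joint law
\begin{align}
\label{eq:joint}
\frac{K_0K_{a_1}\cdots K_{a_t}}{\Omega\,n_0\cdots n_{\chi-1}}\;m_{k^t}(x^t)\prod_{r=t+1}^\chi c_{a_r}(k^{r-1},k^r).
\end{align}
For $t=0$, this follows from Step~2. Suppose that it holds for some $t<\chi$. The next draw depends only on $x^t$, $a_{t+1}$ and $k^{t+1}$. So we may first sum~\eqref{eq:joint} over $k^t$. By Lemma~\ref{lmm:intertwine}, this replaces $m_{k^t}(x^t)\,c_{a_{t+1}}(k^t,k^{t+1})$ with $\int m_{k^{t+1}}(x^{t+1})K_{a_{t+1}}$. This is the normalization constant of the next draw. It cancels, and we obtain~\eqref{eq:joint} for $t+1$.

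For $t=\chi$, no labels remain. So the expectation of $F$ times the indicator of success is $1/\Omega$ times the left-hand side of~\eqref{eq:global}. Proposition~\ref{prop:global} proves both statements.
\end{proof}

\subsection{Polynomial runtime}

\begin{lemma}
\label{lmm:cost}
After $\bigO(\chi^4)$ preprocessing operations, a trial takes $\bigO(\chi^2)$ operations in expectation.
\end{lemma}
\begin{proof}
All labels and all numbers of boundaries are at most $3\chi$.

\emph{Initial labels.} For $n=0$, the weights~\eqref{eq:omega} depend only on $s$. We pick the opening and $s$, and then a uniform labelling with sum $s$. For $n\ge1$, we tabulate the sum of $\prod_{i\le j}x_i^{k_i-1}/k_i!$ over $k_1+\cdots+k_j=s$, for all $j\le n$ and $s\le3\chi$. This takes $\bigO(n\chi^2)$ operations. We then pick $s,k_n,\ldots,k_1$ in turn.

\emph{Moves.} There are $\bigO(\chi)$ classes. Within a class, the total weight of the moves at $i$ is an explicit function of $k_i$, $s$, $L$ and the number of labels equal to $1$. So we can pick $i$ or failure, and then the move and its labels, in $\bigO(\chi)$ operations.

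\emph{Lengths of the opening.} Let $\Gamma_j$ denote a Gamma variable of integer shape $j$. It is a sum of $j$ exponential variables. For $n=0$, draw $v$ from the mixture of $\Gamma_{s+3}$ and $\Gamma_{s+4}$ with weights in the ratio $2:(s+3)$. For a pair of pants, draw independent $\Gamma_{k_i+1}$ and rescale them to have sum $v$. For a torus, draw $(x,2y)$ in the unit square with density proportional to $x^sy$, and rescale so that the larger coordinate is $v$.

\emph{Lengths of the moves.} By~\eqref{eq:kernels}, we have to draw $w>0$ with density proportional to $w^d\,\EE\,\sigma(v-w)$, where now $v=x_iU+\epsilon x_j$ or $v=x_iU$. For a merge, $d=p$ and $y=w$. For a torus move, $d=1$ and $y=w/2$. For a split, $d=p+q+1$, and $(y,z)$ is a pair of independent variables $\Gamma_{p+1},\Gamma_{q+1}$ rescaled to have sum $w$.

We draw the pair $(v,w)$ by rejection, with $\min(1,e^{v-w})$ in place of $\sigma(v-w)$. Each proposal is accepted with probability at least $\frac12$. We have
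\begin{align*}
\int_0^\infty\min(1,e^{v-w})\frac{w^d}{d!}\,\dd w=\begin{cases}e^v&\text{if }v<0,\\ \sum_{j=0}^{d+1}v^j/j!&\text{if }v\ge0.\end{cases}
\end{align*}
So the proposal is a mixture of $\bigO(d)$ components with elementary masses. In each component, $v$ has a density $e^v$ or $v^j$ on an interval, and we draw it by inversion. If $x_i=0$, then the interval is a point. Given $v$, we take $w=\Gamma_{d+1}$ if $v<0$. For the term $j\le d$, we take $w=v+\Gamma_{d+1-j}$. For $j=d+1$, we draw $w$ with density $w^d$ on $[0,v]$. The expected cost of each move is $\bigO(\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The law of the output is given by Theorem~\ref{thm:correct}. It remains to bound the probability of success. Note that $\chi$ is of order $g$.

Let $n=0$. There are at most $s^2$ labellings of three boundaries with sum $s$. By~\eqref{eq:omega}, Theorem~\ref{thm:upper} and~\eqref{eq:moment},
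\begin{align*}
\Omega\le C\chi\sum_{s\ge1}s^3f_\chi(s)\le C\chi^{5/2}(\chi-1)!\,\pi^{2\chi}.
\end{align*}
Mirzakhani and Zograf~\cite[Theorem~1.2]{MZ} proved that $V_g\sqrt g/\big((2g-3)!\,(4\pi^2)^{2g-3}\big)$ has a positive limit. As $\chi=2g-3$, we get $\mathcal NV_g\ge c\chi^{3/2}(\chi-1)!\,\pi^{2\chi}$. So a trial succeeds with probability at least $c/g$.

Let $1\le n\le g^{1/3}$. Then $n\le\chi^{1/3}$, and the probability of success is
\begin{align*}
\frac{\sum_km_k(x)\,Z^{\mathrm c}_\chi(k)}{\sum_km_k(x)\,M_\chi(n,|k|)}.
\end{align*}
We compare the sums term by term, using Theorem~\ref{thm:upper} and Proposition~\ref{prop:lower}. The ratio is at least $c/g$ for $n=1$ and at least $c/g^2$ in general, for every $x$.

The trials are independent. By Lemma~\ref{lmm:cost} and Wald's identity, their total expected cost is $\bigO(g^3)$ for $n\le1$ and $\bigO(g^4)$ in general. The tables take $\bigO(g^4)$ operations and $\bigO(g^3)$ memory.
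\end{proof}

\section{Some applications}
\label{sec:applications}

Mirzakhani's integration formula computes the averages of functions that are sums over multicurves. Sampling applies to any bounded function that can be evaluated.

\begin{corollary}
Let $F:\MM_g\to[0,1]$ be a measurable function that can be evaluated from Fenchel--Nielsen coordinates in time $\tau$. For $\varepsilon,\delta\in(0,\frac12)$, its Weil--Petersson average can be computed up to an error $\varepsilon$, with probability at least $1-\delta$, in expected time $\bigO\big(g^4+(g^3+\tau)\,\varepsilon^{-2}\log(1/\delta)\big)$.
\end{corollary}
\begin{proof}
Average $F$ over independent samples and apply Hoeffding's inequality.
\end{proof}

The rate of success also carries information.

\begin{corollary}
For $g\ge2$, $n\le g^{1/3}$, any $x$ and $\varepsilon\in(0,1)$, the volume $V_{g,n}(x)$ can be computed up to a relative error $\varepsilon$, with probability at least $\frac34$, in expected time $\bigO(g^4\varepsilon^{-2})$.
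\end{corollary}
\begin{proof}
Run $\lceil Cg^2\varepsilon^{-2}\rceil$ trials and multiply the fraction of successes by $\Omega/\mathcal N$. By Theorem~\ref{thm:correct}, the result has mean $V_{g,n}(x)$. Each trial succeeds with probability at least $c/g^2$, so Chebyshev's inequality gives the claim.
\end{proof}

\section{Perspectives \& generalizations}
\label{sec:perspective}

We close with three questions that this article leaves open.

\begin{itemize}
\item Our runtime bound does not cover surfaces with many cusps, such as $n$ proportional to $g$. In that regime, the caps are no longer a small correction. One could try to sum over all planar pieces first, using the tight boundaries of Budd and Zonneveld~\cite{BZ}.

\item We have worked with exact real numbers and have not implemented the algorithm or analysed rounding errors. Since $M_\chi(n,s)\in\pi^{3\chi-s}\,\mathbb Q$, all probabilities in Step~2 of Algorithm~\ref{algo:labels} are rational. Such an analysis therefore only concerns the opening and the continuous coordinates.

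\item The curves of the returned pants decomposition need not be short. For numerical work on the length spectrum or the Laplacian, it would be useful to convert the output efficiently into a Delaunay triangulation.
\end{itemize}

\begin{thebibliography}{99}
\small

\bibitem{Agg} A.~Aggarwal, \emph{Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials}, Invent. Math. 226 (2021), arXiv:2004.05042.

\bibitem{Bor} M.~Borinsky, \emph{Tropicalized quantum field theory and global tropical sampling}, arXiv preprint (August 2025).

\bibitem{BM} R.~Brooks and E.~Makover, \emph{Random construction of Riemann surfaces}, J. Differential Geom. 68 (2004).

\bibitem{BC} T.~Budd and N.~Curien, \emph{Random punctured hyperbolic surfaces \& the Brownian sphere}, arXiv preprint (2025).

\bibitem{BZ} T.~Budd and B.~Zonneveld, \emph{Topological recursion of the Weil--Petersson volumes of hyperbolic surfaces with tight boundaries}, arXiv:2307.04708.

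\bibitem{DGZZ} V.~Delecroix, \'E.~Goujard, P.~Zograf and A.~Zorich, \emph{Uniform lower bound for intersection numbers of $\psi$-classes}, SIGMA 16 (2020).

\bibitem{Devroye} L.~Devroye, \emph{Non-uniform random variate generation}, Springer (1986).

\bibitem{DPT} N.~M.~Doan, H.~Parlier and S.~P.~Tan, \emph{Measuring pants}, arXiv:2002.02738.

\bibitem{GPY} L.~Guth, H.~Parlier and R.~Young, \emph{Pants decompositions of random surfaces}, Geom. Funct. Anal. 21 (2011).

\bibitem{HT} H.~Hu and S.~P.~Tan, \emph{New identities for small hyperbolic surfaces}, Bull. Lond. Math. Soc. 46 (2014), arXiv:1402.1573.

\bibitem{Huber} M.~Huber, \emph{Exact sampling from perfect matchings of dense regular bipartite graphs}, Algorithmica 44 (2006).

\bibitem{LX} K.~Liu and H.~Xu, \emph{Uniform asymptotics and the Weil--Petersson constant}, arXiv:2610.33752.

\bibitem{LT} F.~Luo and S.~P.~Tan, \emph{A dilogarithm identity on moduli spaces of curves}, J. Differential Geom. 97 (2014). Theorem numbers refer to arXiv:1102.2133.

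\bibitem{MNP} M.~Magee, F.~Naud and D.~Puder, \emph{A random cover of a compact hyperbolic surface has relative spectral gap $\frac3{16}-\varepsilon$}, Geom. Funct. Anal. 32 (2022).

\bibitem{Mir07} M.~Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).

\bibitem{Mir13} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013), arXiv:1012.2167.

\bibitem{MZ} M.~Mirzakhani and P.~Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. 25 (2015), arXiv:1112.1151.

\bibitem{MP} S.~F.~Moosavian and R.~Pius, \emph{Hyperbolic geometry and closed bosonic string field theory II: The rules for evaluating the quantum BV master action}, arXiv:1708.04977.

\bibitem{NW} A.~Nijenhuis and H.~S.~Wilf, \emph{Combinatorial algorithms}, 2nd ed., Academic Press (1978).

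\bibitem{Petri} B.~Petri, \emph{Bass notes of random hyperbolic surfaces of large genus}, arXiv:2607.06331.

\bibitem{RP} L.~C.~G.~Rogers and J.~W.~Pitman, \emph{Markov functions}, Ann. Probab. 9 (1981).

\bibitem{SSS} P.~Saad, S.~H.~Shenker and D.~Stanford, \emph{JT gravity as a matrix integral}, arXiv:1903.11115.

\bibitem{Sal} G.~Salvatori, \emph{All loop scattering as a sampling problem}, arXiv preprint (2025).

\bibitem{Wang} Q.~Wang, Z.~Li, B.~Qiu, S.~Wang, Y.~Zhong, K.~Chen and R.~Xia, \emph{Uniform large-genus asymptotics of Weil--Petersson volumes}, arXiv:2610.35492.

\bibitem{Zog} P.~Zograf, \emph{On the large genus asymptotics of Weil--Petersson volumes}, arXiv:0812.0544.

\end{thebibliography}

\end{document}
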